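\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\Ppoly}{\mathrm{P/poly}}
\newcommand{\ioPpoly}{\textup{io-P/poly}}

\title{Tight Inapproximability of Max Independent Set\\ in Every Monotone Graph Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{Max Independent Set} is hard to $n^{1/2-\eps}$-approximate in triangle-free graphs, and this is optimal [Bonnet~'26].
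For other forbidden subgraphs, the hardness exponents of that work are the ones supplied by random graphs, and they do not match the known algorithms.

We identify the threshold in all subgraph-closed classes at once.
Let $h(n)$ be the largest ratio $|V(G)|/\alpha(G)$ among the graphs of the class with at most $n$ vertices.
The number $n/h(n)$ estimates the independence number within a factor $h(n)$.
We prove that, if $h(n)=n^{\Omega(1)}$, then neither the independence number nor the chromatic number can be estimated within $h(n)^{1-\eps}$ in polynomial time, unless $\NP\subseteq\Ppoly$.
In particular, if the Ramsey number of a family $\cF$ versus $K_t$ is $t^{\beta+o(1)}$, then the optimal exponent for estimating either parameter in $\cF$-subgraph-free graphs is exactly $1-1/\beta$.

We also characterize the threshold for algorithms that must output a solution.
If one-way functions exist, any $n^\rho$-approximation algorithm on a subgraph-closed class yields an algorithm that colors \emph{every} graph of the class with $O(n^{\rho+\eps})$ colors.
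Both results come from one reduction, which hides a \textsc{3-SAT} instance inside an arbitrary host graph by deleting edges.
\end{abstract}

\section{Introduction}\label{sec:intro}

In \textsc{Max Independent Set} (\textsc{MIS}), one seeks as many pairwise nonadjacent vertices of a graph $G$ as possible; the optimum is denoted by $\alpha(G)$.
In \textsc{Min Coloring}, one seeks a partition of $V(G)$ into as few independent sets as possible; the optimum is $\chi(G)$.
On $n$-vertex graphs, both problems are NP-hard to approximate within $n^{1-\eps}$~\cite{Hastad,FK,Zuckerman}.
How much easier do they become when the input is restricted to a graph class?

This question was studied for forbidden induced subgraphs in~\cite{BTTW}.
Bonnet~\cite{Bonnet} recently gave the first tight answer with a polynomial factor: in triangle-free graphs the right exponent for \textsc{MIS} is $1/2$, unless $\NP\subseteq\mathrm{BPP}$.
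He also obtained a hardness exponent $\mu(\cF)$ for every finite family $\cF$ of forbidden subgraphs, each containing a cycle, and asked to close the remaining gaps for cliques, bicliques, and girth.
His reduction sparsifies a blow-up of a hard instance at random, so $\mu(\cF)$ is tied to the density at which copies of members of $\cF$ overwhelm a random graph.
For many families, graphs that do polynomially better than random ones are known.
For most families, the extremal graphs are unknown.

We show that one does not need to know them.
A class $\cC$ is \emph{monotone} if it is closed under deleting vertices and edges. We set
\[
 h_\cC(n):=\max\left\{\frac{|V(G)|}{\alpha(G)} \;\middle|\; G\in\cC,\ 1\leq |V(G)|\leq n\right\},
\]
the largest \emph{Hall ratio} of a graph of $\cC$ with at most $n$ vertices.
Every $n$-vertex $G\in\cC$ satisfies
\begin{equation}\label{eq:trivial}
 n/h_\cC(n)\leq\alpha(G)\leq n \qquad\text{and}\qquad 1\leq\chi(G)\leq h_\cC(n)\ln n+1,
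\end{equation}
where the last bound follows by repeatedly removing a maximum independent set.
Thus $\alpha(G)$ can be \emph{estimated} (approximated in value) within a factor $h_\cC(n)$ without reading a single edge.
Our main result is that reading the edges hardly helps.

\begin{theorem}\label{thm:main}
Let $\cC$ be a monotone class and $\eps>0$.
Suppose that a polynomial-time algorithm estimates $\alpha$, or $\chi$, within a factor $h_\cC(n)^{1-\eps}$ on the $n$-vertex graphs of $\cC$.
\begin{enumerate}
 \item[(i)] If $h_\cC(n)=n^{\Omega(1)}$, then $\NP\subseteq\Ppoly$.
 \item[(ii)] If $h_\cC(n)=(\log n)^{\omega(1)}$, then \textsc{3-SAT} on formulas of length $\ell$ has circuits of size $2^{\ell^{o(1)}}$.
\end{enumerate}
\end{theorem}

This pins down the optimal exponent in every monotone class.
For a family $\cF$, the Ramsey number $r(\cF,t)$ is the least $n$ such that every $n$-vertex $\cF$-subgraph-free graph has an independent set of size $t$. We set
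\[
 \rho(\cC):=\limsup_{n\to\infty}\frac{\log h_\cC(n)}{\log n}
 \qquad\text{and}\qquad
 \beta(\cF):=\limsup_{t\to\infty}\frac{\log r(\cF,t)}{\log t}.
\]
As these need not be limits, we use the infinitely-often form of our complexity assumption.

\begin{theorem}\label{thm:exponent}
Let $\cC$ be a monotone class and $\eps>0$.
On $\cC$, both $\alpha$ and $\chi$ can be estimated in polynomial time within $O(n^{\rho(\cC)+\eps})$, and neither can within $n^{\rho(\cC)-\eps}$ unless $\NP\subseteq\ioPpoly$.
If $\cC$ is the class of $\cF$-subgraph-free graphs, for a nonempty family $\cF$ of graphs each having an edge, then
\[\rho(\cC)=1-1/\beta(\cF).\]
\end{theorem}

These lower bounds apply a fortiori to approximation algorithms, which must output a solution.
The bounds~\eqref{eq:trivial}, however, are not constructive.
Our next result identifies the threshold for approximation algorithms as well: it is the best exponent for which~\eqref{eq:trivial} can be made constructive.

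\begin{theorem}\label{thm:search}
Let $\cC$ be a monotone class, $\rho\in[0,1)$, and $\eps>0$.
Suppose that \textsc{MIS} or \textsc{Min Coloring} has a polynomial-time $O(n^\rho)$-approximation algorithm on $\cC$.
Then every $n$-vertex graph of $\cC$ can be properly colored with $O(n^{\rho+\eps})$ colors
\begin{enumerate}
 \item[(i)] by polynomial-size circuits, unless $\NP\subseteq\ioPpoly$;
 \item[(ii)] in randomized polynomial time, if one-way functions exist.
\end{enumerate}
\end{theorem}

Conversely, such a coloring is an $O(n^{\rho+\eps})$-approximation for \textsc{Min Coloring}, and its heaviest color class is one for \textsc{MIS}, even with vertex weights.
So, under either assumption and in the corresponding model of computation, these problems have the same approximation exponent in every monotone class.

All of this rests on a reduction that works inside \emph{any} host graph.

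\begin{theorem}\label{thm:host}
For every rational $\eta\in(0,1)$, there are constants $c\in(0,1)$ and $h_0$, and a randomized polynomial-time algorithm, with the following property.
Given an $N$-vertex graph $R$, an integer $h$ with $h_0\leq h\leq N$, and a 3-CNF formula $\varphi$ of length at most $h^c$, it outputs a spanning subgraph $G$ of $R$ such that
\begin{itemize}
 \item if $\varphi$ is satisfiable, then $\chi(G)\leq h^\eta$;
 \item if $\varphi$ is unsatisfiable and $\alpha(R)\leq N/h$, then $\alpha(G)\leq N/h^{1-\eta}$ with probability at least $1-h^{-4}$.
\end{itemize}
\end{theorem}

The reduction turns $\varphi$ into a small hard graph $H$ and gives each vertex of $R$ a few random labels from $V(H)$.
An edge of $R$ is kept if, in some coordinate, the labels of its endpoints are adjacent in $H$.
For a complete host, this is the randomized graph product of Berman and Schnitger~\cite{BS}, see also~\cite{FK}.
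For a random host, it is close to the random edge deletions of~\cite{RS,BTTW,Bonnet}.

The difficulty is that an arbitrary host has neither all the edges nor random ones.
Two vertices of an independent set $S$ of $G$ may have conflicting labels, simply because they are nonadjacent in $R$.
We get around this by picking a maximal independent set of $R$ in each label class of $S$.
The union $T$ of these sets is small.
Once the labels of $T$ are known, each label of every other vertex of $S$ is confined to an independent set of $H$, which depends on the vertex.
This is unlikely enough for a union bound over $T$.
The general scheme of fingerprints and containers is due to Kleitman and Winston~\cite{KW}, and Alon and R\"odl~\cite{AR} combined it with the superposition of independent random copies.

The argument extends beyond independent sets in graphs.
For a graph $J$, let $\alpha_J(G)$ be the largest size of a set $S\subseteq V(G)$ such that $G[S]$ has no subgraph isomorphic to $J$.
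Define $h_{\cC,J}$ like $h_\cC$, with $\alpha_J$ in place of $\alpha$.

\begin{theorem}\label{thm:general}
Let $J$ be a graph with at least one edge, $\cC$ a monotone class with $h_{\cC,J}(n)=n^{\Omega(1)}$, and $\eps>0$.
No polynomial-time algorithm estimates $\alpha_J$ within $h_{\cC,J}(n)^{1-\eps}$ on $\cC$, unless $\NP\subseteq\Ppoly$.
Likewise, Theorem~\ref{thm:main} holds for the independence number in monotone classes of $q$-uniform hypergraphs, for every fixed $q\geq2$.
\end{theorem}

Let us turn to concrete classes.
Every Ramsey lower bound, however it is proved, is now a hardness result.

\begin{corollary}\label{cor:ramsey}
If $r(\cF,t)\geq t^{\beta-o(1)}$ with $\beta>1$, then for every $\eps>0$, no polynomial-time algorithm estimates $\alpha$ or $\chi$ within $n^{1-1/\beta-\eps}$ on $\cF$-subgraph-free graphs, unless $\NP\subseteq\Ppoly$.
\end{corollary}

The table below compares some resulting hardness exponents with those of~\cite{Bonnet}.
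\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lccc}
\hline
forbidden subgraph & value of $\beta$ & exponent in \cite{Bonnet} & Corollary~\ref{cor:ramsey}\\
\hline
$K_s$, $s\geq4$ & $s-1$ \cite{Bradac} & $\frac{s-1}{s+1}$ & $\frac{s-2}{s-1}$\\
$C_5$ & $\frac{10}{7}$ \cite{CMMV} & $\frac14$ & $\frac3{10}$\\
$C_7$ & $\frac54$ \cite{CMMV} & $\frac16$ & $\frac15$\\
$C_\gamma$, odd $\gamma\geq9$ & $1+\frac{2}{2\gamma-5}$ \cite{CJMPS} & $\frac1{\gamma-1}$ & $\frac2{2\gamma-3}$\\
\hline
\end{tabular}
\end{center}
The first row matches the $n^{\frac{s-2}{s-1}}$-approximation algorithm for $K_s$-free graphs~\cite{BTTW}.

For every $s\geq2$, there are $n$-vertex $K_{s+1}$-free graphs with $\alpha_{K_s}\leq n^{1/2+o(1)}$~\cite{DRR,MSV}.
By Theorem~\ref{thm:general}, the largest $K_s$-free induced subgraph of a $K_{s+1}$-free graph is hard to $n^{1/2-\eps}$-approximate.
This is tight too, since a largest neighborhood or a maximal independent set is a solution of size $\Omega(n^{1/2})$.

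For $\cF=\{C_4\}$, it is known that $3/2\leq\beta(\cF)\leq2$, and Erd\H{o}s conjectured that $\beta(\cF)<2$; see~\cite{CMMV,CJMPS}.
If $\NP\not\subseteq\ioPpoly$, his conjecture is \emph{equivalent} to the existence of a polynomial-time estimation of $\alpha$ within $O(n^{1/2-\eps})$ in $C_4$-subgraph-free graphs, for some $\eps>0$.
In the same way, Theorem~\ref{thm:exponent} shows that, for estimation, the gaps left in~\cite{Bonnet} for biclique subgraphs and for girth are exactly the gaps in the corresponding Ramsey problems.
We do not determine those Ramsey exponents.

We close with the limits of our results.
Circuits appear in Theorem~\ref{thm:main} only because the host is given as advice.
If suitable hosts can be sampled in polynomial time, Theorem~\ref{thm:host} gives hardness under $\NP\not\subseteq\mathrm{BPP}$; random hosts recover the theorems of~\cite{Bonnet} in this way.
Our lower bounds carry over to graphs excluding $\cF$ as induced subgraphs, but need not be tight there.
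Finally, Theorem~\ref{thm:main} does not extend to all hereditary classes, as perfect graphs show.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and classes are nonempty and closed under isomorphism.
We write $[k]:=\{1,\dots,k\}$, and $N_R(v)$ for the neighborhood of $v$ in $R$.

An algorithm \emph{estimates} a parameter $\pi$ \emph{within} $f(n)$ on $\cC$ if, for every $n$-vertex $G\in\cC$, it outputs a number $z$ with $z\leq\pi(G)\leq f(n)\,z$.
All algorithms in our hypotheses may be randomized, with success probability at least $2/3$.
We never need to test membership in $\cC$.
As usual, we ignore the exponentially small error made when sampling from a finite set with random bits.

The length of a formula is measured in bits.
The class $\ioPpoly$ consists of the languages decided by polynomial-size circuits on infinitely many input lengths.
If, for some polynomial $p$ and infinitely many $\ell$, a circuit of size $p(\ell)$ decides \textsc{3-SAT} on all formulas of length at most $\ell$, then $\NP\subseteq\ioPpoly$.

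One-way functions are understood to be secure against polynomial-size circuits.
If they exist, then so does a pseudorandom generator~\cite{HILL}.
This is a polynomial-time map $g\colon\{0,1\}^s\to\{0,1\}^{2s}$ such that polynomial-size circuits have negligible advantage in telling $g(z)$, for uniform $z$, from a uniform string.

Our source of hardness is the following theorem of Feige and Kilian, as derandomized by Zuckerman.

\begin{theorem}[promise version of {\cite[Theorem~1.2]{Zuckerman}}, after \cite{FK}]\label{thm:fk}
For every $\delta\in(0,1/2)$, a polynomial-time algorithm maps each 3-CNF formula $\varphi$ to a graph $H_\varphi$, on $m\geq2$ vertices, such that $\chi(H_\varphi)\leq m^\delta$ if $\varphi$ is satisfiable, and $\alpha(H_\varphi)\leq m^\delta$ otherwise.
\end{theorem}

\section{Construction of the spanning subgraph}\label{sec:construction}

Fix a rational $\delta\in(0,1/2)$.
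We are given a graph $R$ on an $N$-element set $V$, an $m$-vertex graph $H$, and an integer $h$ with $2\leq m\leq h\leq N$.
Let $k$ be the least integer with $m^k\geq h^2$. Then
\begin{equation}\label{eq:k}
 2\leq k\leq 3\log_2h,\qquad m^k\leq h^3,\qquad\text{and}\qquad (m^{\delta-1})^k\leq m^{-k/2}\leq 1/h.
\end{equation}
For every $i\in[k]$ and $v\in V$, draw a \emph{label} $\lambda_i(v)\in V(H)$, uniformly and independently.
Let $F$ be the graph on $V$ with
\[
 uv\in E(F)\iff \lambda_i(u)\lambda_i(v)\in E(H)\text{ for some }i\in[k].
\]
The output is the graph $G$ with vertex set $V$ and edge set $E(R)\cap E(F)$.
It is built in time $N^{O(1)}$, and belongs to every monotone class containing $R$.

\section{Completeness and soundness}\label{sec:soundness}

If $\kappa$ is a proper coloring of $H$, then $v\mapsto(\kappa(\lambda_1(v)),\dots,\kappa(\lambda_k(v)))$ is a proper coloring of $F$.
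With~\eqref{eq:k}, this gives the completeness.

\begin{observation}\label{obs:complete}
If $\chi(H)\leq m^\delta$, then $\chi(G)\leq\chi(F)\leq m^{\delta k}\leq h^{3\delta}$, whatever the labels.
\end{observation}

We prove the soundness in an algorithmic form, which assumes nothing about $\alpha(R)$ or $\alpha(H)$. Set
\[K:=6km\ln(\mathrm eh).\]

\begin{lemma}\label{lem:sound}
With probability at least $1-h^{-4}$, the labels have the following property.
From any independent set $S$ of $G$ with $|S|>KN/h$, one can compute in polynomial time an independent set of $R$ of size more than $N/h$, or an independent set of $H$ of size more than $m^\delta$.
\end{lemma}

For $T\subseteq V$ and $v\in V\setminus T$, let $W(T,v):=N_R(v)\cap T$.
For $i\in[k]$, define the \emph{list}
\[
 L_i(T,v):=\text{the set of isolated vertices of }H\bigl[\lambda_i(W(T,v))\bigr].
\]
Every list is an independent set of $H$. The \emph{container} of $T$ is
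\[
 C(T):=\bigl\{v\in V\setminus T \bigm| \lambda_i(v)\in L_i(T,v)\text{ and }|L_i(T,v)|\leq m^\delta\text{ for every }i\in[k]\bigr\}.
\]
We first show that small sets have small containers.
The proof only uses that $W(T,v)$ is a subset of $T$ chosen independently of the labels.

\begin{lemma}\label{lem:container}
Let $t\geq N/h$ be an integer.
With probability at least $1-h^{-4}$, every $T\subseteq V$ with $|T|\leq t$ satisfies $|T\cup C(T)|\leq 6t\ln(\mathrm eh)$.
\end{lemma}

\begin{proof}
We may assume that $t\leq N$, as the claim is otherwise trivial.
Fix $T$ and condition on the labels of its vertices.
This determines all the lists $L_i(T,v)$.
The events $v\in C(T)$, for $v\in V\setminus T$, are now mutually independent.
By~\eqref{eq:k}, each has probability at most $(m^{\delta-1})^k\leq1/h$. Hence
\[
 \mathbb E\bigl[\mathrm e^{|C(T)|}\bigr]\leq\Bigl(1+\frac{\mathrm e-1}{h}\Bigr)^N\leq \mathrm e^{2N/h}\leq \mathrm e^{2t}.
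\]
By Markov's inequality, $|C(T)|\geq5t\ln(\mathrm eh)$ has probability at most $\mathrm e^{2t}(\mathrm eh)^{-5t}$.
There are at most $(\mathrm eN/t)^t\leq(\mathrm eh)^t$ sets $T$ of size at most $t$.
So the total failure probability is at most $\mathrm e^{2t}(\mathrm eh)^{-4t}\leq h^{-4}$.
\end{proof}

Now let $S$ be an independent set of $G$.
For every $i\in[k]$ and $x\in V(H)$, greedily pick an inclusion-wise maximal independent set $I_{i,x}$ of the graph $R[S\cap\lambda_i^{-1}(x)]$.
We call
\[T_S:=\bigcup_{i\in[k]}\ \bigcup_{x\in V(H)}I_{i,x}\ \subseteq S\]
the \emph{fingerprint} of $S$.

\begin{lemma}\label{lem:fingerprint}
For every $v\in S\setminus T_S$ and $i\in[k]$, we have $\lambda_i(v)\in L_i(T_S,v)$.
\end{lemma}

\begin{proof}
Let $x:=\lambda_i(v)$.
Since $v\notin I_{i,x}$ and $I_{i,x}$ is maximal, $v$ has an $R$-neighbor in $I_{i,x}$.
The $i$-th label of this neighbor is $x$, so $x\in\lambda_i(W(T_S,v))$.

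Now take any $u\in W(T_S,v)$.
The pair $uv$ is an edge of $R$.
It is not an edge of $G$, because $u,v\in S$.
Therefore $uv\notin E(F)$, and $\lambda_i(u)$ is not adjacent to $x$ in $H$.
So $x$ is isolated in $H[\lambda_i(W(T_S,v))]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Set $t:=\lfloor kmN/h\rfloor$.
As $km\geq2$ and $N/h\geq1$, we have $t\geq N/h$.
Assume that the conclusion of Lemma~\ref{lem:container} holds for $t$.
Given $S$, compute all the sets $I_{i,x}$ and all the lists $L_i(T_S,v)$.
If some $I_{i,x}$ has size more than $N/h$, or some list has size more than $m^\delta$, output it.

Suppose that neither happens.
Then $|T_S|\leq t$, and Lemma~\ref{lem:fingerprint} gives $S\subseteq T_S\cup C(T_S)$.
Thus $|S|\leq6t\ln(\mathrm eh)\leq KN/h$, a contradiction.
\end{proof}

\section{Wrapping up}\label{sec:wrap}

\begin{proof}[Proof of Theorem~\ref{thm:host}]
Set $\delta:=\eta/3$, and let $H:=H_\varphi$ be given by Theorem~\ref{thm:fk}.
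Its number of vertices $m$ is polynomial in the length of $\varphi$.
We can thus choose $c$ small enough and $h_0$ large enough that
\begin{equation}\label{eq:parameters}
 m\leq h^{\eta/2}\qquad\text{and}\qquad K\leq 18\,h^{\eta/2}\log_2h\,\ln(\mathrm eh)\leq h^\eta.
\end{equation}
Output the graph $G$ of Section~\ref{sec:construction}.
If $\varphi$ is satisfiable, then $\chi(G)\leq h^\eta$ by Observation~\ref{obs:complete}.
If $\varphi$ is unsatisfiable and $\alpha(R)\leq N/h$, then neither output of Lemma~\ref{lem:sound} exists.
So $\alpha(G)\leq KN/h\leq N/h^{1-\eta}$ with probability at least $1-h^{-4}$.
\end{proof}

Since $\alpha(G)\chi(G)\geq N$, the two cases of Theorem~\ref{thm:host} are a factor $h^{1-2\eta}$ apart for both $\alpha$ and $\chi$.
An estimate within a smaller factor thus decides $\varphi$ with probability at least $2/3-h^{-4}\geq0.6$.
We can hard-wire $R$ and the decision threshold, amplify by majority vote, and fix random bits that work for all formulas~\cite{Adleman}.
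This proves the following.

\begin{observation}\label{obs:circuit}
Let $\eta,c,h_0$ be as in Theorem~\ref{thm:host}.
Let $R$ be an $N$-vertex graph, and $h\geq h_0$ an integer with $\alpha(R)\leq N/h$.
If a fixed polynomial-time algorithm estimates $\alpha$ or $\chi$ within a factor less than $h^{1-2\eta}$ on the spanning subgraphs of $R$, then a circuit of size $N^{O(1)}$ decides \textsc{3-SAT} on the formulas of length at most $h^c$.
\end{observation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps<1$ is rational. Set $\eta:=\eps/3$.
Given a large length $\ell$, set $h:=\lceil\ell^{1/c}\rceil$.
In both cases $h_\cC$ is unbounded, so there is a least $N$ with $h_\cC(N)\geq h$.
By minimality, some $R\in\cC$ has exactly $N$ vertices and $\alpha(R)\leq N/h$.
Deleting a vertex does not increase the independence number, so
\[h_\cC(N)\leq\frac{N}{N-1}\,h_\cC(N-1)<2h.\]
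On the spanning subgraphs of $R$, the algorithm thus achieves a factor of at most $(2h)^{1-3\eta}$, which is less than $h^{1-2\eta}$ for large $h$.
By Observation~\ref{obs:circuit}, a circuit of size $N^{O(1)}$ decides the formulas of length at most $\ell$.

Finally, we bound $N$ using $h_\cC(N-1)<h$.
In case~(i), this gives $N=h^{O(1)}=\ell^{O(1)}$.
In case~(ii), it gives $\log N=h^{o(1)}=\ell^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Write $\rho:=\rho(\cC)$.
The algorithmic claim follows from~\eqref{eq:trivial}, as $h_\cC(n)=O(n^\sigma)$ for any rational $\sigma\in(\rho,\rho+\eps)$.

For the hardness, factors below $1$ are impossible, so we may assume that $0<\eps<\rho$.
Fix a rational $\eta\in(0,\eps/8]$.
For infinitely many $n$, we have $h_\cC(n)\geq n^{\rho-\eps/2}$.
The graphs attaining these maxima have unbounded order.
So, for infinitely many $N$, some $N$-vertex $R\in\cC$ satisfies $\alpha(R)\leq N/h$ with $h:=\lfloor N^{\rho-\eps/2}\rfloor$.
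For large $N$,
\[h^{1-2\eta}\geq\tfrac12N^{\rho-3\eps/4}>N^{\rho-\eps}.\]
As $h^c=N^{\Omega(1)}$, Observation~\ref{obs:circuit} yields $\NP\subseteq\ioPpoly$.

Now let $\cC$ be the class of $\cF$-subgraph-free graphs, and $\beta:=\beta(\cF)$.
We have $1\leq\beta<\infty$, by edgeless graphs and the Erd\H{o}s--Szekeres bound.
For $n=r(\cF,t)-1$, we have $h_\cC(n)\geq n/t$, which implies that $\rho\geq1-1/\beta$.
Conversely, fix $\beta'>\beta$.
Every $n$-vertex $G\in\cC$ satisfies $n<r(\cF,\alpha(G)+1)=O(\alpha(G)^{\beta'})$.
Hence $h_\cC(n)=O(n^{1-1/\beta'})$, and so $\rho\leq1-1/\beta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramsey}]
The least $t$ with $r(\cF,t)>n$ is at most $n^{1/\beta+o(1)}$.
So the class $\cC$ of $\cF$-subgraph-free graphs satisfies $h_\cC(n)\geq n^{1-1/\beta-o(1)}$.
In particular, $n^{1-1/\beta-\eps}\leq h_\cC(n)^{1-\eps}$ for $\eps<1$ and large $n$, and Theorem~\ref{thm:main}(i) applies.
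\end{proof}

\section{From approximation algorithms to colorings}\label{sec:search}

We now use the algorithmic content of Lemma~\ref{lem:sound}.
We hide a satisfiable formula in the graph that we wish to color.
The approximation algorithm must then reveal a large independent set of that graph, or a proof that the formula is satisfiable.

\begin{proof}[Proof of Theorem~\ref{thm:search}]
Decreasing $\eps$, we may assume that $\sigma:=\rho+\eps$ is rational and less than $1$.
Fix a rational $\eta\in(0,\eps/3]$, and take $\delta$ and $c$ as in the proof of Theorem~\ref{thm:host}.
For large $N$, set
\[h:=\lceil N^\sigma\rceil\qquad\text{and}\qquad \ell:=\lfloor h^c\rfloor,\]
so that $N^{\Omega(1)}\leq\ell\leq N$.
To \emph{solve} an $N$-vertex graph $R$ means to find an independent set of $R$ of size more than $N/h$.
To \emph{solve} a formula $\varphi$ means to find an independent set of $H_\varphi$ of size more than $m^\delta$, where $m=|V(H_\varphi)|$.
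Solutions can be verified in polynomial time, and only satisfiable formulas have one.

It is enough to solve every sufficiently large graph of $\cC$.
Indeed, by repeatedly removing solutions, we halve the order of an $N$-vertex graph using $O(N^\sigma)$ colors.
Summing a geometric series, and giving distinct colors to the last $O(1)$ vertices, we use $O(n^\sigma)$ colors in total.

Given an $N$-vertex $R\in\cC$ and a formula $\varphi$ of length at most $\ell$, build $G\in\cC$ as in Theorem~\ref{thm:host} and run the approximation algorithm on it.
Let $S$ be the independent set returned, or a largest class of the coloring returned.
If $\varphi$ is satisfiable, then $\chi(G)\leq h^\eta$.
When the algorithm succeeds, we thus have, using~\eqref{eq:parameters},
\[
 |S|=\Omega(N^{1-\rho}/h^\eta)=\Omega(N^{1-\rho-\eps/3}),
 \qquad\text{whereas}\qquad
 KN/h\leq N^{1-\rho-2\eps/3}.
\]
By Lemma~\ref{lem:sound}, we solve $R$ or $\varphi$ with probability at least $1/2$.
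Let $B(R,\varphi)$ be the procedure that makes $N^3$ independent attempts and outputs the valid solutions found.
It runs in time $N^{O(1)}$ whether or not $\varphi$ is satisfiable.
If $\varphi$ is satisfiable, it solves $R$ or $\varphi$ except with probability at most $2^{-N^3}$.

\medskip\noindent\emph{Proof of (i).}
We use a halving argument in the style of Ko~\cite{Ko}.
Let $X$ be the set of graphs of $\cC$ on $[N]$, and $Y$ the set of satisfiable formulas of length at most $\ell$.
Since $|X||Y|\leq2^{N^2+N+1}<2^{N^3}$, we can fix the random bits of $B$ so that it solves $R$ or $\varphi$ for every $(R,\varphi)\in X\times Y$.
As long as $X$ and $Y$ are nonempty, averaging shows that one of the following steps is possible.
\begin{itemize}
 \item Record some $\varphi\in Y$ such that $B(R,\varphi)$ solves $R$ for at least half of the graphs $R\in X$, and remove these graphs from $X$.
 \item Record some $R\in X$ such that $B(R,\varphi)$ solves $\varphi$ for at least half of the formulas $\varphi\in Y$, and remove these formulas from $Y$.
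\end{itemize}
After $O(N^2)$ steps, $X$ or $Y$ is empty.

If $Y$ is empty, then a formula $\varphi$ of length at most $\ell$ is satisfiable if and only if $B(R,\varphi)$ solves it for some recorded $R$.
This is decided by a circuit of size $N^{O(1)}=\ell^{O(1)}$.
Unless $\NP\subseteq\ioPpoly$, it happens for only finitely many $N$.
For every other large $N$, the set $X$ is empty.
Running $B(R,\varphi)$ for all recorded $\varphi$ then solves every $N$-vertex $R\in\cC$, and this is done by a circuit of size $N^{O(1)}$.

\medskip\noindent\emph{Proof of (ii).}
Let $g\colon\{0,1\}^s\to\{0,1\}^{2s}$ be a pseudorandom generator.
By the Cook--Levin theorem, from $y\in\{0,1\}^{2s}$ we can compute a 3-CNF formula $\varphi_y$ that is satisfiable if and only if $y$ is in the image of $g$.
Its length is at most $s^D$ for some constant $D$. Set $s:=\lfloor\ell^{1/D}\rfloor=N^{\Omega(1)}$.

On input $R$, our algorithm draws a uniform $z\in\{0,1\}^s$ and runs $B(R,\varphi_{g(z)})$.
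Suppose that, for infinitely many $R\in\cC$, this solves the formula with probability at least $1/4$.
For such an $R$, consider the test that accepts $y$ when $B(R,\varphi_y)$ solves $\varphi_y$.
It accepts $g(z)$ with probability at least $1/4$, and a uniform $y$ with probability at most $2^{-s}$.
Hard-wiring $R$ and the best random bits, we get circuits of size $s^{O(1)}$ that break $g$, a contradiction.

As $\varphi_{g(z)}$ is always satisfiable, every sufficiently large $R\in\cC$ is therefore solved with probability at least $3/4-2^{-N^3}$.
Independent repetitions make the failure probability exponentially small in the order of the graph to be colored.
\end{proof}

\section{Generalization to \texorpdfstring{$J$}{J}-free subgraphs and hypergraphs}\label{sec:general}

A \emph{marked hypergraph} on $V$ is a set $\cE$ of triples $(e,v,u)$, where $e\subseteq V$ and $v,u$ are distinct elements of $e$.
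A subset of $V$ is \emph{independent} if it contains no such $e$, and $\alpha(\cE)$ is the largest size of an independent set.
A set $Z$ \emph{dominates} a vertex $v\notin Z$ if some $(e,v,u)\in\cE$ satisfies $e\setminus\{v\}\subseteq Z$.
We keep the notation of Section~\ref{sec:construction}.
The next lemma provides a substitute for maximal independent sets.

\begin{lemma}\label{lem:dominate}
Let $a\geq N/h$ be an integer with $\alpha(\cE)\leq a$.
Every $U\subseteq V$ has a subset $I$ of size at most $6a\log_2h$ that dominates every vertex of $U\setminus I$.
\end{lemma}

\begin{proof}
Suppose that $|U|>2a$.
Pick a uniform $(2a+1)$-subset $Y$ of $U$, then a uniform $v\in Y$, and set $Z:=Y\setminus\{v\}$.
The vertices $w\in Y$ that are not dominated by $Y\setminus\{w\}$ form an independent set, so there are at most $a$ of them.
Thus $Z$ dominates $v$ with probability more than $1/2$.
Given $Z$, the vertex $v$ is uniform in $U\setminus Z$.
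Hence some $Z$ of size $2a$ leaves fewer than $|U|/2$ vertices of $U\setminus Z$ undominated.

Add this $Z$ to $I$, and repeat with the undominated vertices in place of $U$.
After at most $\lceil\log_2h\rceil$ rounds, at most $2a$ vertices remain, and we add them to $I$.
In total, $|I|\leq2a(\lceil\log_2h\rceil+1)\leq6a\log_2h$.
\end{proof}

Set $\cE_F:=\{(e,v,u)\in\cE\mid uv\in E(F)\}$ and $K':=\lceil36km\log_2h\,\ln(\mathrm eh)\rceil=O(m\log^3h)$.

\begin{lemma}\label{lem:marked}
Let $\cE$ be fixed before the labels are drawn, and let $a\geq N/h$ be an integer.
If $\alpha(\cE)\leq a$ and $\alpha(H)\leq m^\delta$, then $\alpha(\cE_F)\leq K'a$ with probability at least $1-h^{-4}$.
\end{lemma}

\begin{proof}
Define lists and containers as in Section~\ref{sec:soundness}, but with
\[W(T,v):=\{u\mid (e,v,u)\in\cE\text{ for some }e\text{ with }e\setminus\{v\}\subseteq T\}.\]
This is a subset of $T$ that does not depend on the labels, so Lemma~\ref{lem:container} still applies.
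Assume that its conclusion holds for $t:=\lfloor6kma\log_2h\rfloor\geq N/h$.

Let $S$ be independent in $\cE_F$.
Let $I_{i,x}$ be given by Lemma~\ref{lem:dominate} for $U=S\cap\lambda_i^{-1}(x)$, and let $T$ be the union of these $km$ sets.
Then $|T|\leq t$.
Take $v\in S\setminus T$ and $i\in[k]$, and set $x:=\lambda_i(v)$.
Since $I_{i,x}$ dominates $v$, we have $x\in\lambda_i(W(T,v))$.
Each $u\in W(T,v)$ comes from a triple $(e,v,u)$ with $e\subseteq S$.
This triple is not in $\cE_F$, so $\lambda_i(u)$ is not adjacent to $x$ in $H$.
Hence $x\in L_i(T,v)$.
All lists have size at most $\alpha(H)\leq m^\delta$, so $S\subseteq T\cup C(T)$, and $|S|\leq6t\ln(\mathrm eh)\leq K'a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $x_1y_1,\dots,x_py_p$ be the edges of $J$.
Fix a rational $\eta\in(0,1)$ and set $\delta:=\eta/(3p)$.
Choose $c\in(0,1)$ so that, for large $h$, every formula $\varphi$ of length at most $h^c$ gives a graph $H=H_\varphi$ with $m\leq h^{\eta/(2p)}$.
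Let $R$ be an $N$-vertex graph with $\alpha_J(R)\leq N/h$.
Draw $p$ independent copies $F_1,\dots,F_p$ of the random graph $F$.
Let $G$ be the spanning subgraph of $R$ formed by the edges that lie in some $F_j$.

If $\varphi$ is satisfiable, then $\chi(G)\leq\prod_j\chi(F_j)\leq h^\eta$ by Observation~\ref{obs:complete}.
Thus $\alpha_J(G)\geq\alpha(G)\geq N/h^\eta$.

Suppose that $\varphi$ is unsatisfiable.
For $0\leq j\leq p$, let $\Psi_j$ be the set of injective homomorphisms $\psi\colon J\to R$ with $\psi(x_i)\psi(y_i)\in E(F_i)$ for every $i\leq j$.
Let $a_j$ be the largest size of a subset of $V$ containing the image of no member of $\Psi_j$.
Then $a_0=\alpha_J(R)\leq N/h$, and $\alpha_J(G)\leq a_p$.
For $j=1,\dots,p$, condition on $F_1,\dots,F_{j-1}$, and apply Lemma~\ref{lem:marked} to $F_j$ and
\[
 \cE:=\bigl\{\bigl(\psi(V(J)),\psi(x_j),\psi(y_j)\bigr)\bigm|\psi\in\Psi_{j-1}\bigr\}.
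\]
If $a_{j-1}\leq(K')^{j-1}\lceil N/h\rceil$, we get $a_j\leq(K')^{j}\lceil N/h\rceil$ except with probability at most $h^{-4}$.
So, for large $h$ and with probability at least $1-ph^{-4}$,
\[\alpha_J(G)\leq2(K')^pN/h\leq N/h^{1-\eta}.\]

For a $q$-uniform hypergraph $R$ with $\alpha(R)\leq N/h$, take the parameters above with $p=1$.
Mark an arbitrary ordered pair in each hyperedge, and let $G$ consist of the hyperedges whose marked pair is an edge of $F$.
Every independent set of $F$ is independent in $G$, so $\alpha(G)\geq N/h^\eta$ if $\varphi$ is satisfiable.
Otherwise, Lemma~\ref{lem:marked} gives $\alpha(G)\leq 2K'N/h\leq N/h^{1-\eta}$ with probability at least $1-h^{-4}$.

In both settings we have a gap of $h^{1-2\eta}$, so Observation~\ref{obs:circuit} carries over.
The rest of the proof of Theorem~\ref{thm:main} only uses that the parameter does not increase when a vertex is deleted, and it applies unchanged.
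\end{proof}

\paragraph*{AI disclosure.}
This paper, including its proofs, was produced by an AI system.

\begin{thebibliography}{99}

\bibitem{Adleman}
L.~Adleman. Two theorems on random polynomial time. In \emph{FOCS 1978}, pages 75--83.

\bibitem{AR}
N.~Alon and V.~R\"odl. Sharp bounds for some multicolor Ramsey numbers. \emph{Combinatorica}, 25:125--141, 2005.

\bibitem{BS}
P.~Berman and G.~Schnitger. On the complexity of approximating the independent set problem. \emph{Information and Computation}, 96:77--94, 1992.

\bibitem{Bonnet}
\'E.~Bonnet. Tight inapproximability of Max Independent Set in triangle-free graphs. arXiv:2608.06493, 2026.

\bibitem{BTTW}
\'E.~Bonnet, S.~Thomass\'e, X.~T. Tran, and R.~Watrigant. An algorithmic weakening of the Erd\H{o}s--Hajnal conjecture. In \emph{ESA 2020}, LIPIcs 173, pages 23:1--23:18.

\bibitem{Bradac}
D.~Brada\v{c}. Off-diagonal Ramsey numbers. arXiv:2605.28793, 2026.

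\bibitem{CJMPS}
M.~Campos, M.~Jenssen, M.~Michelen, F.~Pfender, and J.~Sahasrabudhe. A polynomial improvement for the odd cycle-complete Ramsey numbers. arXiv:2511.10641, 2025.

\bibitem{CMMV}
D.~Conlon, S.~Mattheus, D.~Mubayi, and J.~Verstra\"ete. Ramsey numbers and the Zarankiewicz problem. arXiv:2307.08694, 2023.

\bibitem{DRR}
A.~Dudek, T.~Retter, and V.~R\"odl. On generalized Ramsey numbers of Erd\H{o}s and Rogers. \emph{Journal of Combinatorial Theory, Series B}, 109:213--227, 2014.

\bibitem{FK}
U.~Feige and J.~Kilian. Zero knowledge and the chromatic number. \emph{Journal of Computer and System Sciences}, 57:187--199, 1998.

\bibitem{Hastad}
J.~H{\aa}stad. Clique is hard to approximate within $n^{1-\eps}$. In \emph{FOCS 1996}, pages 627--636.

\bibitem{HILL}
J.~H{\aa}stad, R.~Impagliazzo, L.~A. Levin, and M.~Luby. A pseudorandom generator from any one-way function. \emph{SIAM Journal on Computing}, 28:1364--1396, 1999.

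\bibitem{KW}
D.~J. Kleitman and K.~J. Winston. On the number of graphs without 4-cycles. \emph{Discrete Mathematics}, 41:167--172, 1982.

\bibitem{Ko}
K.-I. Ko. On self-reducibility and weak P-selectivity. \emph{Journal of Computer and System Sciences}, 26:209--221, 1983.

\bibitem{MSV}
R.~Morris, J.~Sahasrabudhe, and J.~Verstra\"ete. On the Erd\H{o}s--Rogers function. arXiv:2607.16118, 2026.

\bibitem{RS}
D.~Reichman and I.~Shinkar. On percolation and NP-hardness. arXiv:1508.02071, 2015.

\bibitem{Zuckerman}
D.~Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. \emph{Theory of Computing}, 3:103--128, 2007.

\end{thebibliography}
\end{document}
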